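# Partial regularity of stationary $p$-harmonic and fractional harmonic maps into arbitrary closed manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove ε-regularity and partial regularity for stationary $p$-harmonic maps, $1<p\le n$, and for stationary fractional harmonic maps, into any closed manifold. In particular, stationary $n$-harmonic maps on $n$-dimensional domains are $C^{1,\beta}$. The proof uses no gauge, moving frame or compensated compactness. Stationarity supplies the cancellation that was previously obtained from symmetries of the target.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be open and let $N\subset\mathbb R^d$ be a closed submanifold. A map into $N$ is *stationary* for an energy if it is critical under compactly supported variations of both the target and the domain.

The fine regularity theory of stationary maps rests on an ε-regularity theorem. For the fractional energy and the $p$-energy, that theorem has required a symmetric target, except when $s=1/2$ or $p=2$. Thus the results of He–Xiang–Zheng [HXZ] are confined to spheres, and those of Naber–Valtorta–Veronelli [NVV] on stationary maps to homogeneous spaces. We prove ε-regularity for all targets.

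### Previous results

**The $p$-energy.** For $p=2$, partial regularity of stationary maps is due to Evans [Ev] for spheres and to Bethuel [Be] in general; see also [RS]. For $p\ne2$, minimizers into any target were treated by Hardt–Lin [HL], Fuchs and Luckhaus. Stationary maps were treated for spheres by Fuchs, Strzelecki, Takeuchi and Mou–Yang, and for homogeneous targets by Toro–Wang [TW]. The general case is recorded as open in [NVV] and as a conjecture in [DL].

For $p=n>2$, Martino–Schikorra [MaS] prove continuity under the extra hypothesis $\nabla u\in L^{(n,2)}$. The antisymmetric structure that suffices for $p=2$ does not give continuity in this case [Sch].

**The fractional energy.** This is
$$\iint_{(\mathbb R^n)^2\setminus(\Omega^c)^2}\frac{|u(x)-u(x')|^2}{|x-x'|^{n+2s}}\,dx\,dx',\qquad u:\mathbb R^n\to N.$$
For $s=1/2$, general targets are covered by [DR] when $n=1$, and by Scheven's free boundary theorem [Sc] through the harmonic extension [MS]. For $s\neq1/2$ and $n>2s$, partial regularity was proved for spheres by Millot–Pegon–Schikorra [MPS]. The later works [KNS, BC, HXZ] also concern spheres. For general targets, the only result I know concerns minimizers with $n=1$ [MSY].

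### New results

**Theorem A.** *Let $1<p\le n$ and $\Lambda>0$. Suppose that $u\in W^{1,p}(\Omega;\mathbb R^d)$ satisfies, in distributions,*
$$-\operatorname{div}(|\nabla u|^{p-2}\nabla u)=f,\qquad |f|\le\Lambda|\nabla u|^p,\tag{1.1}$$
$$\operatorname{div}\big(|\nabla u|^p\,\mathrm{Id}-p|\nabla u|^{p-2}\nabla u^T\nabla u\big)=0.\tag{1.2}$$

*(a) For each $\gamma\in(0,1)$ there are $\varepsilon,C>0$, depending only on $n,d,p,\gamma$, such that if $B_2\subset\Omega$ and $\Lambda^p\int_{B_2}|\nabla u|^p\le\varepsilon$, then*
$$[u]_{C^{0,\gamma}(B_1)}\le C\|\nabla u\|_{L^p(B_2)}.$$

*(b) There is a relatively closed set $\Sigma$ with $\mathcal H^{n-p}(\Sigma)=0$ such that $u\in C^{1,\beta}_{\rm loc}(\Omega\setminus\Sigma)$ for some $\beta>0$. If $p$ is not an integer, then $\dim_{\mathcal H}\Sigma\le n-\lfloor p\rfloor-1$.*

A stationary $p$-harmonic map satisfies (1.1) and (1.2), with $\Lambda$ a bound for the second fundamental form of $N$.

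**Corollary B.** *Theorem A holds for stationary $p$-harmonic maps into any closed $C^2$ submanifold. In particular, such maps have no singular points when $p=n$.*

**Theorem C.** *Let $s\in(0,1)\setminus\{1/2\}$ and $n>2s$, and let $N$ be any smooth closed submanifold. Let $u:\mathbb R^n\to N$ be stationary $s$-harmonic in $\Omega$, with Caffarelli–Silvestre extension $U(x,t)$.*

*(a) If $\overline{B_2}\subset\Omega$ and $\int_{B_2^+}t^{1-2s}|\nabla U|^2\le\varepsilon(n,s,N)$, then $u\in C^\infty(B_1)$.*

*(b) The map $u$ is smooth in $\Omega$ outside a relatively closed set of Hausdorff dimension at most $n-1$ if $s<1/2$, and at most $n-2$ if $s>1/2$.*

The dimension bound for non-integer $p$ is attained by $x'/|x'|$, $x'\in\mathbb R^{\lfloor p\rfloor+1}$. The bounds in Theorem C are attained by examples in [MPS]. All results here are interior results on Euclidean domains. They do not address weakly $n$-harmonic maps that are not stationary.

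### Method

If the monotone density is nearly constant *relative to its own size*, the energy lies near a plane of dimension $n-p$. For non-integer $p$ this is impossible. The density therefore decays on average, which is enough to control the critical term in (1.1). The fractional case is similar.

For integer $p$ the energy could a priori sit in long necks around such planes. We show that the stress tensor is almost nonnegative, in a weak sense, on the set where the gradient is large. This allows a Pohozaev argument in the necks without knowing any regularity there.

Several ideas are borrowed. The plane-fitting estimate is that of [NV1], also used in [HXZ]. Non-integrality of the dimension was used in [NVV, MPS] to deduce compactness *from* ε-regularity. The centre-of-mass argument is in the spirit of [Al] and [NV2]. Comparison with spherical means comes from [SU]. For $n=p=2$, the principle that conformality can replace structure in the equation goes back to Grüter [Gr].

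### Quoted results

Write $(g)_B$ for the mean of $g$ over $B$. We use three results on the $p$-Laplace system.

**(R1)** [Uh, GM, AF] If $\Delta_ph=0$ in $B_R$, then $\sup_{B_{R/2}}|\nabla h|^p\le C(|\nabla h|^p)_{B_R}$. With $V(\xi)=|\xi|^{(p-2)/2}\xi$, the mean square oscillation of $V(\nabla h)$ on $B_\rho$ is at most $C(\rho/R)^c$ times that on $B_R$.

**(R2)** [DM] For each $\eta>0$ there is $\eta'>0$ with the following property. Suppose $\int_{B_1}|\nabla v|^p\le1$ and $|\int|\nabla v|^{p-2}\nabla v\cdot\nabla\varphi|\le\eta'\|\nabla\varphi\|_\infty$ for all $\varphi\in C_c^1(B_1)$. Then there is $h$ with $\Delta_ph=0$, $\int_{B_1}|\nabla h|^p\le1$ and $\int_{B_1}|v-h|^p\le\eta$.

**(R3)** [KM] If $p\ge2$, $u\in W^{1,p}$ and $-\Delta_pu=f\in L^1$, then for a.e. $x$ and every ball $B_r(x)\Subset\Omega$,
$$|\nabla u(x)|\le C_0(|\nabla u|)_{B_r(x)}+C_0\Big(\int_0^r t^{-n}\int_{B_t(x)}|f|\;dt\Big)^{1/(p-1)}.$$

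For $p=2$, (R3) is classical. In [KM] it is stated for limits of solutions with smooth data. Our $u$ is locally such a limit: mollify $f$, which converges in both $L^1$ and $W^{-1,p'}$, and solve the Dirichlet problem with boundary values $u$.

## 2. Pinched balls are flat

Replacing $u$ by $\Lambda u$, we take $\Lambda=1$ and call $u$ a *solution*. Solutions are preserved by translations and dilations of the domain. Until Section 7, $C$ and $c$ are positive constants depending only on $n,d,p$. Put
$$m=n-p,\quad e=|\nabla u|^p,\quad\mu=e\,dx,\quad A=|\nabla u|^{p-2}\nabla u^T\nabla u,\quad T=e\,\mathrm{Id}-pA.$$
Then $A\ge0$, $\operatorname{tr}A=e$ and $\operatorname{div}T=0$. Write $A[\xi]=\xi\cdot A\xi$.

Testing with $\psi\nabla\Phi-\Phi\nabla\psi$ gives
$$\int\psi\,T:\nabla^2\Phi=\int\Phi\,T:\nabla^2\psi\tag{2.1}$$
for $C^2$ functions whose supports meet in a compact subset of the domain.

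Let $k(x)=(1-|x|^2)_+^3$ and $\theta(x,r)=r^{-m}\int k((x'-x)/r)\,d\mu(x')$. Testing with $k((x'-x)/r)(x'-x)$ gives the monotonicity formula
$$r\partial_r\theta(x,r)=6p\,r^{-m-2}\int\Big(1-\frac{|x'-x|^2}{r^2}\Big)_+^2A(x')[x'-x]\,dx'.\tag{2.2}$$
In particular, if $\mu(B_2)\le W$, then $\mu(B_r(x))\le CWr^m$ whenever $x\in B_{3/2}$ and $B_r(x)\subset B_2$.

For a solution in $B_{200}$ and $0<\sigma\le1$, define the relative pinching
$$D_\sigma=\int_{B_8}\Big(1-\frac{\theta(x,\sigma)}{\theta(x,100)}\Big)d\mu(x).$$
Note that $D_\sigma\ge D_1$.

**Lemma 1.** *There is $\varepsilon_0>0$ such that the following holds. Suppose $D_1<\varepsilon_0\mu(B_2)$ and put $M=\mu(B_3)$. Then $p$ is an integer,*
$$\mu(B_{50})\le CM,\qquad\int_{B_8}\big(\theta(x,32)-\theta(x,\sigma)\big)d\mu\le CMD_\sigma,\tag{2.3}$$
*and there is an affine $m$-plane $L$ meeting $B_3$ such that*
$$\int_{B_8}\operatorname{dist}(x,L)^2d\mu\le CD_1,\qquad\mu(B_{1/2}(x))\ge cM\quad\text{for }x\in L\cap B_7.\tag{2.4}$$

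*Proof.* Some $x_0\in B_2$ has $\theta(x_0,100)\le2\theta(x_0,1)\le2M$. Hence $\mu(B_{50})\le CM$, so $\theta(x,32)\le CM$ on $B_8$. Now (2.3) follows from monotonicity. By (2.2),
$$J:=\int_{B_8}\int_{B_8}A(x')[x'-x]\,dx'\,d\mu(x)\le CMD_1.$$

It suffices to prove the other claims along a subsequence of any sequence of solutions with $D_1/\mu(B_2)\to0$. Let $M^{-1}A\,dx\rightharpoonup\mathsf a\,\mu_\infty$, where $\mathsf a\ge0$ and $\operatorname{tr}\mathsf a=1$. Then $\mu_\infty(\overline{B_3})\ge1$, and $(\mathrm{Id}-p\mathsf a)\mu_\infty$ is divergence free.

Let $L_\infty$ be the affine hull of $\operatorname{spt}\mu_\infty\cap B_8$, and let $P_\infty$ be the projection onto its normal space. Since $J/M^2\to0$, we have $\mathsf a(x')(x'-x)=0$ for $\mu_\infty$-a.e. $x'\in B_8$ and all $x\in L_\infty$. Thus $\mathsf a=\mathsf aP_\infty$ in $B_8$.

Test with $\psi z\xi$, where $\psi\in C_c^\infty(B_8)$, $\xi$ is a constant vector, and $z$ is an affine function vanishing on $L_\infty$. This gives $(\mathrm{Id}-p\mathsf a)P_\infty=0$, so $\mathsf a=P_\infty/p$. Taking traces, $L_\infty$ has codimension $p$. In particular, $p$ is an integer.

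The divergence condition now says that $\mu_\infty$ is invariant along $L_\infty$. So in $B_8$ it equals $c_\infty\mathcal H^m|_{L_\infty}$ with $c_\infty\ge c$.

It follows that, far along the sequence, $\bar A=\int_{B_8}A$ has $p$ eigenvalues at least $cM$. Let $P$ project onto the span of the corresponding eigenvectors, and let $\bar x$ be the barycentre of $\mu|_{B_8}$. Then
$$J\ge\int_{B_8}\bar A[x-\bar x]\,d\mu\ge cM\int_{B_8}|P(x-\bar x)|^2d\mu.$$
This is the first estimate in (2.4), with $L=\bar x+\ker P$. It forces $L$ to meet $B_3$ and to converge to $L_\infty$, and the second estimate follows. ∎

Define
$$b(x,r)=\begin{cases}r^{-m}\mu(B_r(x)),&p\notin\mathbb N,\\[2pt] \inf_L r^{-m-2}\int_{B_r(x)}\operatorname{dist}(\cdot,L)^2d\mu,&p\in\mathbb N,\end{cases}\qquad\mathcal B(x)=\int_0^1b(x,r)\,r^{-p}\,dr,$$
where $L$ ranges over affine $m$-planes.

**Lemma 2.** *If $u$ is a solution in $B_2$ and $\mu(B_2)\le W$, then $\int_{B_1}|\nabla u|\,\mathcal B\,dx\le CW^{1+1/p}$.*

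*Proof.* First consider a solution in $B_{200}$. For $x\in B_1$ we have $b(x,1)\le CD_1$. This follows from Lemma 1 if that lemma applies, and otherwise from $b(x,1)\le\mu(B_2)$.

Also $\int_{B_1}|\nabla u|\le C\theta(x',100)^{1/p}$ for every $x'\in B_8$. Since $1-t\le p(1-t^{1/p})$ on $[0,1]$,
$$\int_{B_1}|\nabla u|\,b(x,1)\,dx\le C\int_{B_8}\big(\theta(x,100)^{1/p}-\theta(x,1)^{1/p}\big)d\mu.$$

Now rescale this to radius $r\le1/400$ and sum over a cover of $B_1$ with bounded overlap:
$$r^{1-p}\int_{B_1}|\nabla u|\,b(x,r)\,dx\le C\int_{B_{3/2}}\big(\theta(x,100r)^{1/p}-\theta(x,r)^{1/p}\big)d\mu.$$
On integration against $dr/r$, the right side telescopes and is at most $CW^{1+1/p}$. For $r>1/400$, use $b\le CW$. ∎

## 3. Energy decay and the non-integer case

**Proposition 3.** *For each $\rho\in(0,1/8)$ there is $\varepsilon(\rho)>0$ such that every solution with $W=\mu(B_2)\le\varepsilon(\rho)$ satisfies $\rho^{-m}\mu(B_\rho)\le C\rho^pW$. Here $C$ is independent of $\rho$.*

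Given $\gamma<1$, choose $\rho$ small and iterate Proposition 3 at each $x\in B_1$. For small $W$ this gives
$$\mu(B_r(x))\le C_\gamma W r^{m+p\gamma}\qquad(x\in B_1,\ r\le1).\tag{3.1}$$
Morrey's lemma then yields Theorem A(a).

*Proof of Proposition 3 for $p\notin\mathbb N$.* Here $\mathcal B(x)=\int_0^1\mu(B_r(x))r^{-n}dr$. The usual bound of $|u-(u)_{B_1}|$ by the Riesz potential of $|\nabla u|$, together with Lemma 2, gives
$$\int_{B_1}|u-(u)_{B_1}|\,d\mu\le C\int_{B_1}|\nabla u(x)|\int_{B_1}\frac{d\mu(x')}{|x-x'|^{n-1}}\,dx\le CW^{1+1/p}.$$
By truncation we may therefore test (1.1) with $\eta^p(u-(u)_{B_1})$, where $\eta$ is a cutoff. We obtain
$$\mu(B_{1/2})\le C\int_{B_1}|u-(u)_{B_1}|^p+CW^{1+1/p}.$$
After rescaling and using monotonicity, this becomes
$$\rho^{-m}\mu(B_\rho)\le C\big(|u-(u)_{B_{2\rho}}|^p\big)_{B_{2\rho}}+CW^{1+1/p}.$$
The $p$-Laplacian of $W^{-1/p}u$ has $L^1$ norm at most $W^{1/p}$. By (R2) and (R1), the right side is at most $C\rho^pW$ once $W$ is small in terms of $\rho$. ∎

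## 4. Integer $p$: positivity of the stress

From here until the end of the proof of Proposition 3, $p\ge2$ is an integer. Given an affine $m$-plane $L$, write $x=(y,z)\in\mathbb R^m\times\mathbb R^p$ with $L=\{z=0\}$. Let $P$ be the normal projection and put $a_L=A:(\mathrm{Id}-P)$. Then
$$T:P=p\,a_L.\tag{4.1}$$
The case $m=0$ is included, with $\mathbb R^0$ a point of unit measure.

Put $I(x,r)=\int_0^r\mu(B_t(x))t^{-n}dt$. Fix $C_1$ such that $\mu(B_2)\le W$ implies $2C_0(|\nabla u|)_{B_1(x)}\le C_1W^{1/p}$ for all $x\in B_1$.

**Lemma 4.** *Let $u$ be a solution in $B_2$ with $\mu(B_2)\le W$, and let $Z=\{|\nabla u|>C_1W^{1/p}\}$. Then*
$$\int_{Z\cap B_1}|\nabla u|^{p-1}\le CW,\qquad\int_ZT:S\ge-CW^{1+c}\|S\|_{C^1}$$
*for every $S\in C_c^1(B_1)$ with values in the nonnegative symmetric matrices.*

*Proof.* By (R3), $|\nabla u|^{p-1}\le CI(\cdot,1)$ a.e. on $Z\cap B_1$. Since $\int_{B_1}I(x,1)\,dx\le CW$, the first claim follows.

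For the second we may assume that $W$ is small. Choose a dyadic number $\tau$ with $\tau^{2n+4}$ comparable to $W^{1/p}$. Call $x\in B_1$ *flat* if, for some dyadic $r\le\tau$ and some $m$-plane $L$,
$$r^{-1}\int_{B_{nr}(x)}|z|\,d\mu<\tau^2\mu(B_{\tau r}(x)).\tag{4.2}$$

*Non-flat points.* At such a point, $|z|/r\le\tau^{n+2}+\tau^{-n-2}|z|^2/r^2$ gives
$$\tau^2\mu(B_{\tau r}(x))\le\tau^{n+2}\mu(B_{nr}(x))+C\tau^{-n-2}r^mb(x,nr)$$
for every dyadic $r\le\tau$. Multiply by $\tau^{-2}(\tau r)^{1-n}$ and sum over $r$:
$$I(x,\tau^2)\le C\tau I(x,1)+C\tau^{-2n-3}\mathcal B(x).$$
Also $I(x,1)\le I(x,\tau^2)+\tau^{-2n}W$. Hence $I(x,1)\le C\tau^{-2n-3}(W+\mathcal B(x))$ at a.e. non-flat point. By Lemma 2,
$$\mu(\{x\in Z\cap B_1:\ x\text{ not flat}\})\le C\tau^{-2n-3}\int_{B_1}|\nabla u|(W+\mathcal B)\le C\tau W.\tag{4.3}$$

*Flat points.* Translate the dyadic grid by a uniformly random vector in $[0,1)^n$. Fix a flat point $x$, with $r$ and $L$ as in (4.2). Let $Q$ be the random cube of side $r$ containing $x$.

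The $z_j$-column of $T$ equals $\operatorname{div}(z_jT)$. Convolve this identity with the indicator of a cube of side $r$, whose perimeter is $2nr^{n-1}$. This gives
$$\mathbb E\Big|\int_QTP\Big|\le Cr^{-1}\int_{B_{nr}(x)}|z|\,d\mu\le C\tau^2\mu(B_{\tau r}(x)).$$
So with probability at least $1-C\tau$ we have both $Q\supset B_{\tau r}(x)$ and $|\int_QTP|\le\tau\mu(Q)$.

In that event (4.1) gives $\int_Qa_L\le C\tau\mu(Q)$. Therefore $\int_QT$ is within $C\tau\mu(Q)$ of the nonnegative matrix $\mu(Q)(\mathrm{Id}-P)$. Splitting $Q$ at $|z|=\tau r$ and using (4.2) also gives $\mu(Q\setminus Z)\le C\tau W|Q|+\tau\mu(Q)$. Thus
$$\int_{Q\cap Z}T\ge-C\tau\big(\mu(Q)+W|Q|\big)\mathrm{Id}.\tag{4.4}$$

For each grid, take the maximal cubes among those that have side at most $\tau$, meet $B_1$ and satisfy (4.4). They are disjoint and lie in $B_2$. By Fubini and (4.3), for some grid they cover $Z\cap B_1$ up to $\mu$-measure $C\tau W$.

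On each cube, replace $S$ by its value at the centre and apply (4.4). Summing gives $\int_ZT:S\ge-C\tau W\|S\|_{C^1}$. ∎

## 5. Integer $p$: the neck estimate

Fix $K=4^n+2^{n+1}C_0$. Let $E(r,\alpha)$ be the set of points $x$ such that
$$K^{-1}\alpha^{2p}\le r^pe(x)\le K\alpha\,r^{-m}\mu(B_r(x)),\qquad|\nabla u(x)|\le K(|\nabla u|)_{B_r(x)}.\tag{5.1}$$
These conditions are scale invariant. In Section 6 we show that almost every point of large gradient belongs to one of these sets. By Fubini,
$$\mu(E')\le C\alpha\,\mu(\{\operatorname{dist}(\cdot,E')<r\})\qquad\text{for measurable }E'\subset E(r,\alpha).\tag{5.2}$$
This bound cannot be summed over all scales $r$. The next one can.

**Proposition 5.** *There are $\varepsilon_1,\alpha_0,c_1>0$, depending only on $n,d,p$, with the following property. Let $0<\alpha\le\alpha_0$ and put*
$$\kappa=\alpha^{\varepsilon_1},\qquad r=\kappa^5,\qquad\sigma=\alpha^{2p+2}.$$
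*If $u$ is a solution in $B_{200}$ with $\mu(B_{200})\le1$, then*
$$\mu(E(r,\alpha)\cap B_1)\le C\alpha^{c_1}D_\sigma.$$

*Proof.* Write $E=E(r,\alpha)\cap B_1$, $D=D_\sigma$ and $\ell=\log(1/\alpha)$. We may assume $E\neq\emptyset$. By (5.2) we may also assume $D<\alpha^{1/2}\mu(B_2)$. Lemma 1 then supplies $M\le1$ and a plane $L$, and
$$D\le D/M\le\alpha^{1/2}.$$

The constants $C,c$ below do not depend on $\varepsilon_1$ or $\alpha$. We choose $\varepsilon_1$, and then $\alpha_0$, so small that each of the finitely many quantities $\kappa^{-C}\alpha^c$ that occur is at most $\kappa$. In particular, every error $\kappa^{-C}D^{1+c}$ is at most $\kappa D$.

Use coordinates $(y,z)$ centred at the point of $L$ nearest to $0$. The balls $B_R$ remain centred at $0$. The cylinder $\{|y|\le4,\ |z|\le2\}$ lies in $B_7$. Fix a smooth nonincreasing function $\phi$ with $\phi=1$ on $[0,1]$ and $\phi=0$ on $[2,\infty)$.

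**Step 1. Most of the energy lies in a thin core.** Let
$$\Gamma=\{x\in B_8:\theta(x,\sigma)\ge\tfrac12\theta(x,100)\}.$$
Then $\mu(B_8\setminus\Gamma)\le2D$, and $\theta(\cdot,\sigma)\ge cM$ on $\Gamma$. Since $\int_{B_8}\theta(x,\sigma)\,dx\le C\sigma^pM$, we have $|\Gamma|\le C\sigma^p$. Hence $(\int_\Gamma|\nabla u|)^p\le C\sigma$.

By the last condition in (5.1),
$$e(x)\le C(e\mathbf 1_{\Gamma^c})_{B_r(x)}+Cr^{-np}\sigma\qquad(x\in E).\tag{5.3}$$
Since $E\ne\emptyset$, the first condition in (5.1) gives $\alpha^{2p}\le Cr^{-np}(D+\sigma)\le\alpha^{-1/2}(D+\sigma)$. It follows that
$$\sigma\le\alpha D,\qquad\int_{B_8}|\nabla u|\le CD^{1/p},\qquad e\le\kappa^{-C}D\ \text{ on }E.\tag{5.4}$$

If $x\in B_7$ and $|z|\ge\kappa^9$, then (2.4) gives $\theta(x,\sigma)\le\theta(x,\kappa^9/2)\le\kappa^{-C}D\le\kappa M$. Such a point is not in $\Gamma$. Thus
$$\mu(B_7\cap\{|z|\ge\kappa^9\})\le2D.\tag{5.5}$$

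**Step 2. The core is close to a smooth graph.** We construct $h:\{|y|<2\}\to\mathbb R^p$ with
$$\|h\|_{C^2}\le C(D/M)^{1/2},\qquad\int_{\{|y|<2,\ |z|<1/2\}}|z-h(y)|\,d\mu\le C\ell D.\tag{5.6}$$
It is essential that the second bound is linear in $D$.

Let $\nu=(a_L+|z|^2e)\mathbf 1_{B_7}dx$. Apply (2.1) with $\Phi=|z|^2/2$. Together with (2.4) and (4.1), it shows that $\nu$ has mass at most $CD$.

For $|y|<3$ and $t\le1$ define the mass and first moment
$$\big(g_t(y),q_t(y)\big)=t^{-m}\int k\Big(\frac{y'-y}t\Big)\phi(|z'|)\,(1,z')\,d\mu(y',z').$$
By Lemma 1, $g_1\ge cM$, $\|g_1\|_{C^2}\le CM$ and $\|q_1\|_{C^2}\le C(MD)^{1/2}$. So $h=q_1/g_1$ satisfies the first bound in (5.6).

A direct computation gives
$$t\partial_t\Big[t^{-m}k\Big(\frac{y'-y}t\Big)\Big]=\Delta_{y'}\psi,\qquad\psi=\frac{t^{2-m}}8\Big(1-\frac{|y'-y|^2}{t^2}\Big)_+^4.$$
Use (2.1) with this $\psi$, and with $\Phi=\phi(|z'|)$ or $\Phi=z'_j\phi(|z'|)$. We have $|T:\nabla^2\psi-e\Delta\psi|\le Ct^{-m}a_L$, and $\nabla^2\Phi$ vanishes for $|z'|<1$. Hence
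$$|t\partial_tg_t(y)|+|t\partial_tq_t(y)|\le Ct^{-m}\nu(\{|y'-y|<t\}).$$
Set $G(\tilde y)=\int_\sigma^1t^{-m}\nu(\{|y'-\tilde y|<2t\})\,dt/t$. Then $\int_{\mathbb R^m}G\le C\ell D$, and
$$|g_\sigma(y)-g_1(y)|+|q_\sigma(y)-q_1(y)|\le CG(\tilde y)\qquad\text{if }|y-\tilde y|\le\sigma.\tag{5.7}$$

Let $x=(y,z)$ with $|y|<2$ and $|z|<1/2$. The part of the mass $g_\sigma(y)$ carried by $\{|z'-z|<\sigma\}$ is at least $\theta(x,\sigma)$. Thus
$$|g_\sigma(y)z-q_\sigma(y)|\le\sigma g_\sigma(y)+3\big(g_\sigma(y)-\theta(x,\sigma)\big).$$
Also $k(y'-y)-k(x'-x)\le3|z'-z|^2$, so $g_1(y)-\theta(x,1)\le C(M|z|^2+D)$. Combine these two estimates with (5.7) and the trivial bound $|z-h(y)|\le C$. For $|y-\tilde y|\le\sigma$ we get
$$M|z-h(y)|\le C\Big[\min(G(\tilde y),M)+\sigma M+M|z|^2+D+\theta(x,1)-\theta(x,\sigma)\Big].$$

Average in $\tilde y$ against $\sigma^{-m}k((y-\tilde y)/\sigma)$, and integrate in $d\mu(x)$. Since $g_\sigma\le C(M+G)$, the first term contributes at most
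$$C\int_{|\tilde y|<3}\min(G,M)\,g_\sigma\,d\tilde y\le CM\int G\le C\ell MD.$$
The other terms contribute at most $CMD$, by (2.3), (2.4) and (5.4). This proves (5.6).

**Step 3. A Lipschitz approximation away from the core.** Put
$$O=B_6\cap\{|z|>\kappa^8\},\qquad O'=B_5\cap\{|z|>2\kappa^8\}.$$
Let $\rho=\kappa^8/4$. By (5.5), Lemma 4 applies to $u(x+\rho\,\cdot)$ for every $x\in O$, with $W=2\rho^{-m}D$. In the original variables its threshold is $\lambda=C_1(2\rho^{-n}D)^{1/p}$.

Let $Z=O\cap\{|\nabla u|>\lambda\}$. A covering and a partition of unity give
$$\int_Z|\nabla u|^{p-1}\le\kappa^{-C}D,\qquad\int_ZT:S\ge-\kappa^{-C}D^{1+c}\|S\|_{C^1}\quad\text{for }0\le S\in C^1_c(O).$$

Let $\mathcal M$ be the centred maximal operator, and put $F=Z\cup\{\mathcal M(|\nabla u|\mathbf 1_Z)>\lambda\}$. The weak $L^1$ inequality gives
$$|F|\le C\lambda^{1-p}\int_Z|\nabla u|^{p-1}\le\kappa^{-C}D^{1/p}.$$
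On $O'\setminus F$ we have $\mathcal M(|\nabla u|\mathbf 1_{B_6})\le\kappa^{-C}D^{1/p}$. Indeed, balls of radius at most $\kappa^8$ stay in $O$, and (5.4) handles larger balls.

By the usual Lipschitz truncation, there is $v:\mathbb R^n\to\mathbb R^d$ with $\operatorname{Lip}v\le\kappa^{-C}D^{1/p}$ and $\nabla v=\nabla u$ a.e. on $O'\setminus F$. Let $e_v,A_v,T_v$ be the quantities associated with $v$.

Both $\int_Fe_v$ and $\int_{O\cap F\setminus Z}e$ are at most $\kappa^{-C}D^{1+1/p}$. Also $\int_{O\cap F}(|\nabla u|^{p-1}+|\nabla v|^{p-1})\le\kappa^{-C}D$. Together with (1.1), (5.4) and (5.5), these bounds give
$$\int T:S\ge\int T_v:S-\kappa^{-C}D^{1+c}\|S\|_{C^1}\qquad\text{for }0\le S\in C_c^1(O'),\tag{5.8}$$
$$\Big|\int|\nabla v|^{p-2}\nabla v\cdot\nabla\varphi\Big|\le\kappa^{-C}D\,\|\varphi\|_{W^{1,\infty}}\qquad\text{for }\varphi\in\operatorname{Lip}_c(O'),\tag{5.9}$$
$$\int_{O'}e_v\le CD,\qquad\mu(E\cap F)\le\kappa D.\tag{5.10}$$

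**Step 4. The energy of $v$ is small in the middle of the neck.** Choose a maximal $\kappa/2$-separated set $\{y_i\}$ in $\{|y|\le1\}$. Put $x_i=(y_i,h(y_i))$ and $\psi_i=\phi(|x-x_i|/\kappa)$. The supports of the $\psi_i$ have bounded overlap, and $\sum_i\psi_i\ge1$ on $\{|y|\le1,\ |z|\le2r\}$.

Let $L_i$ be the tangent plane to the graph of $h$ at $x_i$. Suppressing the index $i$, write $\delta=\operatorname{dist}(\cdot,L_i)$ and $a=a_{L_i}$, and let $P$ be the normal projection of $L_i$. Let $P'=P-\nabla\delta\otimes\nabla\delta$ be the projection onto the angular directions, and put $e'_v=A_v:P'\le e_v$. For a quantity $w$ depending on $i$, write $\langle w\rangle=\sum_i\int\psi_iw$.

On $\operatorname{spt}\psi_i$, (5.6) gives
$$\big|\delta-|z|\big|\le\kappa^9,\qquad\delta\le|z-h(y)|+C\kappa^2(D/M)^{1/2}.$$

*Pohozaev inequality.* For $\kappa^7\le R\le\kappa^3$ put
$$\phi_R=\phi(\delta/R),\qquad\omega_R=R\partial_R\phi_R\ge0,\qquad\Phi=\int_0^\delta t\,\phi(t/R)\,dt.$$
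Then $0\le\Phi\le2\min(\delta,\kappa^3)^2$ and $\nabla^2\Phi=(\phi_R-\omega_R)P+\omega_RP'$. By (2.1) and (5.6),
$$|\langle T:\nabla^2\Phi\rangle|\le C\kappa^{-2}\big(\kappa^3\ell D+\kappa^4D\big)\le C\ell\kappa D.$$
Apply (5.8) to $S=\psi_i\omega_RP'$, which is supported in $O'$. Since $T:P=pa$ and $T_v:P'=(p-1)e_v-pe_v'$, we obtain
$$p\langle\phi_Ra\rangle+(p-1)\langle\omega_Re_v\rangle\le p\langle\omega_R(a+e'_v)\rangle+C\ell\kappa D.\tag{5.11}$$

Let $t_0=\log(1/\kappa)$. For $0\le t\le2t_0$ define
$$R_\pm=r\exp(\pm t),\qquad\eta_t=\phi_{R_+}-\phi_{R_-},\qquad H(t)=\langle\eta_t(a+e_v)\rangle.$$
Then $\partial_t\eta_t=\omega_{R_+}+\omega_{R_-}$. Use (5.11) once at $R=R_+$, and once integrated against $dR/R$ over $[R_-,R_+]$. This gives
$$\langle\eta_ta\rangle\le H'(t)+C\ell\kappa D,\qquad\langle\eta_te_v\rangle\le2\langle\eta_t(a+e_v')\rangle+C\ell^2\kappa D.\tag{5.12}$$

*Angular energy.* Fix $i$ and put $\zeta=\psi_i\eta_t$. Consider the $(p-1)$-spheres formed by points with a given projection onto $L_i$ and a given value of $\delta$. Let $\bar v$ be the mean of $v$ over these spheres.

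On each sphere $\zeta$ and $|\nabla\zeta|$ are constant. So are the derivatives of $\bar v$ along $L_i$ and along $\nabla\delta$, while the same derivatives of $v-\bar v$ have mean zero. The angular derivatives of $\bar v$ vanish. Hence
$$\int\zeta|\nabla\bar v|^{p-2}\nabla\bar v\cdot\nabla(v-\bar v)=0.$$
For $p\ge2$ we have $(|\xi|^{p-2}\xi-|\xi'|^{p-2}\xi')\cdot(\xi-\xi')\ge\frac12|\xi|^{p-2}|\xi-\xi'|^2$. Use this, then (5.9) with $\varphi=\zeta(v-\bar v)$, and then the Poincaré inequality on the spheres:
$$\frac12\int\zeta e_v'\le\int\zeta|\nabla v|^{p-2}\nabla v\cdot\nabla(v-\bar v)\le C\int\delta|\nabla\zeta|\,e_v+\kappa^{-C}D^{1+1/p}.$$
Moreover $\delta|\nabla\zeta|\le\psi_i\partial_t\eta_t+C\kappa^2\mathbf 1_{O'\cap\operatorname{spt}\psi_i}$. Summing over $i$ gives
$$\langle\eta_te'_v\rangle\le CH'(t)+C\kappa D.\tag{5.13}$$

*Hole filling.* By (5.12) and (5.13), $H\le CH'+C\ell^2\kappa D$ on $[0,2t_0]$. By (5.5) and (5.10), $H(2t_0)\le CD$. Integrating the differential inequality gives
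$$H(t_0)\le C(\kappa^c+\ell^2\kappa)D.\tag{5.14}$$

**Step 5. Conclusion.** Split $E$ into three parts.

- The part where $|z|>2r$ has $\mu$-measure at most $C\alpha D$, by (5.2) and (5.5).
- Where $3\kappa r\le|z|\le2r$ we have $\sum_i\psi_i\eta_{t_0}\ge1$. This part has measure at most $H(t_0)+\mu(E\cap F)$, which is bounded by (5.14) and (5.10).
- The part where $|z|<3\kappa r$ has measure at most $C\kappa^pD+Cr^{-np}\sigma\le C\kappa D$, by (5.3), Fubini and (5.4).

Since $\kappa=\alpha^{\varepsilon_1}$, the proposition follows. ∎

## 6. Proof of Theorem A

*Proof of Proposition 3 for $p\in\mathbb N$.* Let $W=\mu(B_2)$ be small, and let $Z$ be as in Lemma 4. We show that
$$\mu(Z\cap B_1)\le CW^{1+c}.\tag{6.1}$$
This suffices, because then $\mu(B_\rho)\le C\rho^nW+CW^{1+c}$.

*Choice of a scale at each point.* Let $x\in Z\cap B_1$ be a Lebesgue point of $e$ at which (R3) holds. Put $g=|\nabla u(x)|$ and $\vartheta(t)=t^{-m}\mu(B_t(x))$. As $t\to0$ we have $\vartheta(t)\sim|B_1|(tg)^p$. So there is a largest $t_*\in(0,1]$ such that $\vartheta(t)\le(tg)^{p-1/2}$ on $(0,t_*]$.

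Since also $\vartheta\le CW$, for small $W$ we have
$$I(x,t_*)\le g^{p-1}\int_0^\infty\min(\xi^{-1/2},CW\xi^{-p})\,d\xi\le\Big(\frac g{2C_0}\Big)^{p-1}.$$
By (R3), $g\le2C_0(|\nabla u|)_{B_{t_*}(x)}$. Because $x\in Z$, this forces $t_*<1$. Hence $\vartheta(t_*)=(t_*g)^{p-1/2}$.

With $\alpha_*=(t_*g)^{1/2}$, we therefore have
$$t_*^pe(x)=\alpha_*^{2p}=\alpha_*\vartheta(t_*),\qquad\alpha_*^{2p-1}\le CW.$$
Round $t_*$ and $\alpha_*$ up to dyadic numbers $r\le1$ and $\alpha\le CW^{1/(2p-1)}$. Then $x\in E(r,\alpha)$.

*Summation over scales.* Fix such an $\alpha$, and let $\kappa,\sigma,\ell$ be as in Section 5. For each dyadic $r\le1$ put $R=\kappa^{-5}r$. There are at most $C\ell$ values of $r$ with $R>1/400$. By (5.2), each contributes at most $C\alpha W$.

If $R\le1/400$, cover $E(r,\alpha)\cap B_1$ by balls $B_R(x_i)$ centred in that set, such that the balls $B_{8R}(x_i)$ have bounded overlap. For $x\in B_{8R}(x_i)$, monotonicity and (5.1) give
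$$\theta(x,100R)\ge c\,\theta(x_i,2R)\ge c\,\theta(x_i,2r)\ge c\,\alpha^{2p-1}\ge\alpha^{2p}.$$
Put $\Theta(x,t)=\log(\theta(x,t)+\alpha^{2p})$. At these points,
$$1-\frac{\theta(x,\sigma R)}{\theta(x,100R)}\le2\big(\Theta(x,100R)-\Theta(x,\sigma R)\big).$$
Proposition 5, applied to each $u(x_i+R\,\cdot)$, now yields
$$\mu(E(r,\alpha)\cap B_1)\le C\alpha^{c_1}\int_{B_{3/2}}\big(\Theta(x,100R)-\Theta(x,\sigma R)\big)d\mu.$$
The function $\Theta(x,\cdot)$ is nondecreasing, with total variation at most $C\ell$ on $(0,1/4]$. Each $t$ belongs to at most $C\ell$ of the intervals $[\sigma R,100R]$. Hence
$$\sum_r\mu(E(r,\alpha)\cap B_1)\le C\alpha^{c}\ell^2W.$$
Summing over dyadic $\alpha\le CW^{1/(2p-1)}$ proves (6.1). ∎

This completes the proof of Theorem A(a).

*Proof of Theorem A(b).* Let $\Sigma=\{x:\theta(x,0+)>0\}$. By (3.1), $\Sigma$ is relatively closed and $\theta(\cdot,0+)\ge c$ on $\Sigma$. The standard density theorem for integrable functions gives $\mathcal H^m(\Sigma)=0$.

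*Gradient regularity.* Near a point outside $\Sigma$, the decay (3.1) holds with some fixed $\gamma>p/(p+1)$. On a small ball $B_r$ let $h$ solve $\Delta_ph=0$ with the boundary values of $u$. The maximum principle gives $|u-h|\le Cr^\gamma$, with $C$ now depending on $u$. Testing both equations with $u-h$ gives
$$\int_{B_r}|V(\nabla u)-V(\nabla h)|^2\le Cr^{n-p+(p+1)\gamma}.$$
The exponent exceeds $n$. By (R1) and Campanato's iteration, $V(\nabla u)$ is Hölder continuous, and so is $\nabla u$.

*Dimension.* Let $l=\lfloor m\rfloor$, and work in a compact subset of $\Omega$. For each $\eta>0$, $\Sigma$ is the union over large $j$ of
$$\Sigma_{\eta,j}=\{x\in\Sigma:\theta(x,1/j)-\theta(x,0+)\le\eta\}.$$
We claim that for every $\tau>0$ there is $\eta>0$ such that $\Sigma_{\eta,j}\cap B_r(x)$ lies within $\tau r$ of an $l$-plane, whenever $x\in\Sigma_{\eta,j}$ and $8r\le1/j$.

If not, rescale, let $\eta\to0$, and pass to a limit $\mathsf a\mu_\infty$ of the measures $A\,dx$. By (2.2) we obtain affinely independent points $x_0=0,x_1,\dots,x_{l+1}$ such that $\mathsf a(x)(x-x_i)=0$ for $\mu_\infty$-a.e. $x\in B_2$. So $\mathsf a\xi=0$ for all $\xi$ in their span.

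Testing with $\psi\xi$ shows that $\mu_\infty$ is invariant in these $l+1$ directions. Hence $\mu_\infty(B_\rho)=O(\rho^{l+1})$. This contradicts $\mu_\infty(B_\rho)\ge c\rho^m$, and proves the claim.

Thus $\Sigma_{\eta,j}\cap B_r(x)$ is covered by $C\tau^{-l}$ balls of radius $4\tau r$ centred on $\Sigma_{\eta,j}$. Iterating gives $\dim_{\mathcal H}\Sigma\le\log(C\tau^{-l})/\log(1/(4\tau))$. Letting $\tau\to0$ gives $\dim_{\mathcal H}\Sigma\le l$. For non-integer $p$, $l=n-\lfloor p\rfloor-1$. ∎

## 7. Proof of Theorem C

Constants now depend on $n,s,N$. Put $a=1-2s$ and $m=n-2s$. Write $X=(x,t)$ and $B_r^+=\{|X|<r,\ t\ge0\}$, and define
$$\mu=t^a|\nabla U|^2dX,\qquad A=t^a\nabla U^T\nabla U.$$
We use the standard extension formulas for the two first variations [MPS, §2]. They do not depend on the target, and they give
$$\int t^a\nabla U\cdot\nabla\Phi=0,\qquad\int\Big(\operatorname{div}Y+a\frac{Y_{n+1}}t\Big)d\mu=2\int A:\nabla Y.\tag{7.1}$$
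Here $\Phi$ and $Y$ have compact support in $\{t>0\}\cup(\Omega\times\{0\})$. The map $\Phi\in H^1(t^a)\cap L^\infty$ has trace tangent to $N$ at $u$. The field $Y$ is smooth, with $Y_{n+1}=0$ on $\{t=0\}$.

Define $\theta(x,r)$ as before, for centres $x\in\mathbb R^n\times\{0\}$. Formula (2.2) holds with $p=2$ and the present $m$. Interior estimates for $\operatorname{div}(t^a\nabla U)=0$ give
$$t\,|\nabla U(x,t)|\le C\theta(x,4t)^{1/2}.\tag{7.2}$$

**Step 1. There are no pinched balls.** For a map that is stationary near $\overline{B_{200}}$, we claim that
$$\mu(B_2^+)\le C\int_{B_8^+}\Big(1-\frac{\theta(x,1)}{\theta(x,100)}\Big)d\mu(x,t).\tag{7.3}$$

Otherwise, the start of the proof of Lemma 1 gives a nonzero limit $\mathsf a\mu_\infty$ on $B_8^+$ satisfying the second identity in (7.1). Moreover $\mathsf a(X)(X-x)=0$ for $\mu_\infty$-a.e. $X$ and every $x\in L$. Here $L\subset\mathbb R^n$ is the affine hull of the vertical projection of $\operatorname{spt}\mu_\infty\cap B_8^+$.

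We first check that $\mu_\infty$ vanishes on $\{t>0\}$. If $L\ne\mathbb R^n$, this holds because $\mu_\infty$ is absolutely continuous there, by (7.2). If $L=\mathbb R^n$, the vectors $X-x$ span $\mathbb R^{n+1}$ when $t>0$, which is incompatible with $\operatorname{tr}\mathsf a=1$.

So $\mu_\infty$ is carried by $L$, and $\mathsf a$ annihilates the directions of $L$. Let $\pi_L$ be the orthogonal projection of $\mathbb R^{n+1}$ onto $L$, and test with $Y=\psi\,(X-\pi_LX)$. This gives $n+1-\dim L+a=2$, that is, $\dim L=n-2s$. This is impossible for $s\ne1/2$, so (7.3) holds.

**Step 2. A Caccioppoli inequality.** Let $W=\mu(B_2^+)$. As in Lemma 2, rescaling (7.3) and covering gives, for $r\le1/400$,
$$\int_{B_1^+\cap\{t<r\}}\theta(x,4r)^{1/2}d\mu\le C\int_{B_{3/2}^+}\big(\theta(x,100r)^{1/2}-\theta(x,r)^{1/2}\big)d\mu.$$
The integral of the right side against $dr/r$ is at most $CW^{3/2}$.

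Let $\bar U$ be the weighted mean of $U$ on $B_1^+$, and let $w_0\in N$ be a point nearest to $\bar U$. The trace and Poincaré inequalities give
$$|w_0-\bar U|^2\le C\int_{B_1}|u-\bar U|^2\le CW.$$
Integrating (7.2) vertically gives, on $B_1^+$,
$$|U(x,t)-w_0|\le CW^{1/2}+C\int_{\min(t,1/400)}^{1/400}\theta(x,4r)^{1/2}\frac{dr}r.$$
Therefore $\int_{B_1^+}|U-w_0|\,d\mu\le CW^{3/2}$.

Let $\Pi$ be the nearest point projection onto $N$. Let $\chi$ be a cutoff supported in a tubular neighbourhood of $N$ and equal to $1$ near $N$. For $w\in N$, let $P(w)$ be the projection onto the normal space. The vector field
$$\Xi(w)=w-w_0-\chi(w)P(\Pi w)(\Pi w-w_0)$$
is tangent to $N$ along $N$. It satisfies $|\Xi(w)|+|D\Xi(w)-\mathrm{Id}|\le C|w-w_0|$. Taking $\Phi=\eta^2\,\Xi(U)$ in (7.1), with $\eta$ a cutoff, gives
$$\mu(B_{1/2}^+)\le C\int_{B_1^+}t^a|U-\bar U|^2+C\int_{B_1}|u-\bar U|^2+CW^{3/2}.\tag{7.4}$$

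**Step 3. Decay.** Consider any sequence of maps with $0<W\to0$. Along a subsequence, $w_0\to w_\infty$, and $W^{-1/2}(U-w_0)$ converges to some $U_\infty$. The convergence is weak in $H^1(B_1^+,t^a)$, strong in $L^2(t^a)$, and strong in $L^2(B_1)$ for the traces.

Since $|P(w_0)(u-w_0)|\le C|u-w_0|^2$, the normal part $P(w_\infty)U_\infty$ has zero trace. Test (7.1) with $(\mathrm{Id}-\chi(U)P(\Pi U))\Phi$, for smooth $\Phi$. In the limit, the tangential part of $U_\infty$ satisfies the homogeneous conormal condition. Both parts solve the interior equation.

After odd and even reflection respectively, both parts solve $\operatorname{div}(|t|^a\nabla\,\cdot\,)=0$ in a full ball. By difference quotients, so do all their $x$-derivatives. Solutions of this equation are locally bounded in terms of their weighted $L^2$ norm [FKS].

The equation then gives $|\partial_t(t^a\partial_tU_\infty)|\le Ct^a$, and so $|\partial_tU_\infty|\le Ct^{2s-1}$ on $B_{1/2}^+$. Hence
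$$\operatorname{osc}_{B_{2\rho}^+}U_\infty\le C\rho^{\min(1,2s)}.$$
Combining this with (7.4) at scale $2\rho$ shows that
$$\rho^{-m}\mu(B_\rho^+)\le C\rho^{2\min(1,2s)}W\qquad\text{whenever }W\le\varepsilon(\rho).$$

Fix $\gamma$ with $s<\gamma<\min(1,2s)$. For small $W$, iteration gives $\theta(x,r)\le Cr^{2\gamma}W$ for $x\in B_1$ and $r\le1$. The trace Poincaré inequality and Campanato's criterion give $u\in C^{0,\gamma}_{\rm loc}(B_1)$.

**Step 4. Smoothness.** The tangential part of $(-\Delta)^su$ vanishes, so
$$(-\Delta)^su(x)=c_{n,s}\int\frac{P(u(x))\big(u(x)-u(x+h)\big)}{|h|^{n+2s}}\,dh.$$
The smooth function $\chi(w)\chi(w')P(\Pi w)(\Pi w-\Pi w')$ vanishes to second order on $\{w=w'\}$. The numerator is therefore a quadratic form in $u(x+h)-u(x)$, with coefficients smooth in $(u(x),u(x+h))$.

Suppose $u\in C^\beta_{\rm loc}$ with $\beta\ge\gamma$, where $\beta$ and $\beta-s$ are not integers. For small $h$, the local $C^{\beta-s}$ norm of the numerator is at most
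$$C\|u(\cdot+h)-u\|_{C^{\beta-s}}\,\|u(\cdot+h)-u\|_{L^\infty}\le C|h|^{s+\gamma}.$$
This is integrable against $|h|^{-n-2s}$ near $0$, because $\gamma>s$. The contribution of the remaining $h$, cut off smoothly, is locally $C^\beta$.

So $(-\Delta)^su\in C^{\beta-s}_{\rm loc}$. Interior Schauder estimates give $u\in C^{\beta'}_{\rm loc}$ for all $\beta'<\beta+s$. Iterating proves (a).

Finally, Steps 3 and 4 show that $u$ is smooth outside the relatively closed set $\Sigma=\{\theta(\cdot,0+)>0\}$, and that $\theta(\cdot,0+)\ge c$ on $\Sigma$. The dimension argument of Section 6 applies unchanged, since its test fields $\psi\xi$ are horizontal. It gives $\dim_{\mathcal H}\Sigma\le\lfloor n-2s\rfloor$, which is (b). ∎
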